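\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\theoremstyle{plain}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Fp}{\mathbb F_p}
\newcommand{\D}{\mathbb D}
\newcommand{\PP}{\mathbb P}
\newcommand{\Sg}{\mathfrak S}
\newcommand{\cC}{\mathcal C}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\DM}{\mathbf{DM}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\pd}{pd}

\begin{document}
\title{Good reduction of abelian varieties over smooth bases in positive characteristic}
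\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the criterion of N\'eron--Ogg--Shafarevich fails over smooth surfaces in every positive characteristic, even up to isogeny. We prove that it holds \'etale locally over every smooth variety once an abelian scheme is added as a factor. As an application, we determine the local structure of dualizable relative $1$-motives.
\end{abstract}

\noindent Mathematics Subject Classification (2020): 14K15, 14L05, 14F30, 14C15

\noindent Keywords: abelian scheme, good reduction, $p$-divisible group, $1$-motive

\section{Introduction}
Let $S$ be a smooth connected variety over a perfect field $k$, with function field $K$.
Let $\ell$ be a prime invertible in $k$, and let $A$ be an abelian variety over $K$.
The rational Tate module $V_\ell A$ is called \emph{unramified on $S$} if the Galois action on it factors through $\pi_1(S)$.
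This is the case when $A$ extends to an abelian scheme over $S$.

Our subject is the converse. Two cases are classical.

\begin{thm}[N\'eron--Ogg--Shafarevich, Serre--Tate \cite{ST}]\label{nos}
If $\dim S=1$ and $V_\ell A$ is unramified on $S$, then $A$ extends to an abelian scheme over $S$.
\end{thm}

\begin{thm}[Grothendieck {\cite[\S4]{Gr}}]\label{gro}
If $k$ has characteristic zero, the same conclusion holds in every dimension.
\end{thm}

From now on $k$ has characteristic $p>0$.
Then Theorem \ref{gro} is false.
For instance, one can pull back a non-constant pencil of supersingular abelian surfaces \cite{MB} along $\mathbb A^2\setminus\{0\}\to\PP^1$.
There are related examples of Raynaud--Ogus--Gabber and of Vasiu--Zink in mixed characteristic (\cite[\S6]{dJO}, \cite{VZ}).
All these examples are, by construction, isogenous to abelian schemes which do extend.
This leaves the question, which goes back to the discussion in \cite[\S4]{Gr}, whether Theorem \ref{gro} holds in characteristic $p$ up to isogeny.
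The answer is negative.

\begin{thm}[Theorem \ref{example}]\label{thA}
Let $k$ be algebraically closed.
There are a smooth connected surface $S$ over $k$, a closed point $s$, and a principally polarized abelian scheme $A$ of relative dimension two over $S\setminus\{s\}$ with the following property.
Over the fraction field of $\widehat{\cO}_{S,s}$, the variety $A$ is not isogenous to the generic fibre of any abelian scheme over $\widehat{\cO}_{S,s}$.
\end{thm}

Here $V_\ell A$ is unramified on $S$ by Zariski--Nagata purity.
Our main result gives a form of the criterion which is true in every dimension.

\begin{thm}[Theorem \ref{main}]\label{thB}
The module $V_\ell A$ is unramified on $S$ if and only if, \'etale locally on $S$, there are abelian schemes $B$ and $C$ such that $A\times C_K$ is isogenous to $B_K$.
\end{thm}

\begin{cor}[Corollary \ref{poincare}]
There is a smooth surface over which the category of abelian schemes up to isogeny is not idempotent complete.
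\end{cor}

A parallel problem arises for motives.
Pepin Lehalleur \cite{PL1,PL2} constructed an abelian category of relative $1$-motives inside the triangulated category $\DM(S)$ of rational motives.
Over a regular base, Deligne $1$-motives up to isogeny embed fully faithfully in it as dualizable objects.
One would like to know whether they account for all such objects.
We call an object of $\DM(S)$ a \emph{smooth $1$-motive} if it is dualizable and all its fibres are Deligne $1$-motives (Definition \ref{smooth}).

\begin{thm}[Theorem \ref{motives}]\label{thC}
Every smooth $1$-motive over $S$ is, \'etale locally, a direct summand of the motive of a Deligne $1$-motive.
The passage to a direct summand is necessary, already for surfaces.
\end{thm}

\begin{rmk}
Theorems \ref{thB} and \ref{thC} are local statements.
We do not decide whether $B$ and $C$ can be chosen over the whole of $S$, and we do not treat bases of mixed characteristic.
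\end{rmk}

\medskip
The proof of Theorem \ref{thB} starts from a purity theorem of Kedlaya and Shiho, by which the $F$-isocrystal of $A$ extends to $S$.
The extension contains a lattice stable under $F$ and $V$, but this lattice need not be free.
The main point is that its projective dimension drops when it is glued, along a suitable torsion module, to the Dieudonn\'e module of an abelian scheme (Lemma \ref{key} and Proposition \ref{stable}).
The auxiliary abelian schemes come from Raynaud's embedding theorem, which is also used in the counterexamples of \cite{dJO,VZ}.

For Theorem \ref{thA} we deform the supersingular pencil along the exceptional curve of a blow-up.
We arrange that the generic member is ordinary and has irreducible monodromy modulo $p$.
Its only $p$-power isogenies are then built from Frobenius and Verschiebung, and these cannot make the pencil constant.

\medskip
Section 2 collects what we need about abelian schemes and Dieudonn\'e crystals.
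Section 3 contains the proof of Theorem \ref{thB}, and Section 4 that of Theorem \ref{thA}.
Section 5 treats $1$-motives.
Appendix A proves the two lemmas of commutative algebra on which Section 3 rests.

\subsection*{Notation}
\begin{enumerate}
\item When $k$ is algebraically closed, we put $R=k[[x_1,\dots,x_d]]$ and write $L$ for its fraction field.
\item We put $\Sg=W(k)[[x_1,\dots,x_d]]$ and $J=(x_1,\dots,x_d)\subset\Sg$.
The $p$-adic completion of $\Sg_{(p)}$ is denoted by $O$. It is a Cohen ring of $L$.
\item The Frobenius lift of $\Sg$ or $O$ with $x_i\mapsto x_i^p$ is denoted by $\varphi$. It is finite and free.
Connections are taken with respect to the free module of differentials with basis $dx_1,\dots,dx_d$.
\item Projective dimensions and Ext groups are taken over $\Sg$, unless another ring is indicated.
\end{enumerate}

\section{Abelian schemes and Dieudonn\'e crystals}
In this section $k$ is algebraically closed.

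\subsection{Extension of abelian schemes}
Let $X$ be a normal noetherian integral $\Fp$-scheme. We use two extension theorems.
\begin{enumerate}[(E1)]
\item A homomorphism between the generic fibres of two abelian schemes over $X$ extends uniquely to $X$ (\cite[I.2.7]{FC}).
\item The same holds for $p$-divisible groups. Over a discrete valuation ring this is de Jong's theorem \cite[Corollary 1.2]{dJ2}. The general case follows because maps of vector bundles on $X$ extend across codimension two.
\end{enumerate}
We also use rigidity: a homomorphism between constant abelian schemes over a connected $k$-variety is constant.

The next proposition is a version of an argument of Faltings--Chai \cite[V.6]{FC} and Vasiu \cite{Va}.

\begin{prop}\label{extend}
Let $B$ be an abelian variety over $L$ with trivial Galois action on $V_\ell B$.
If $B[p^\infty]$ extends to a $p$-divisible group $G$ over $R$, then $B$ extends to an abelian scheme over $R$.
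\end{prop}

\begin{proof}
Choose a polarization of $B$ and a full level $\ell^n$ structure with $n$ large.
They give an $L$-point of a quasi-projective fine moduli scheme $\cM$ over $k$.
Let $\overline{\cM}$ be a projective compactification, and let $X_0$ be the closure of this point in $\overline{\cM}_R$.

Every non-generic point of $X_0$ is the centre of a discrete valuation ring of $L$ containing $R$ (\cite[II, 7.1.7]{EGA}).
The variety $B$ has good reduction over such a ring (\cite[7.4/5]{BLR}), and the polarization and the level structure extend.
Hence $X_0\subset\cM_R$.
Let $X$ be the normalization of $X_0$.
It is proper and birational over $R$, and it carries an abelian scheme $B_X$ extending $B$.
By (E2), we have $B_X[p^\infty]\simeq G_X$.

Let $\Gamma$ be a smooth connected proper curve mapping to the closed fibre of $X$.
The $p$-divisible groups of $B_\Gamma$ and of its dual $B^t_\Gamma$ are constant.
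So $(B_\Gamma\times B_\Gamma^t)^4$ has trivial Hodge bundle.
This abelian scheme has a level structure, and it has a principal polarization by Zarhin's trick.
The determinant of the Hodge bundle is ample on the Siegel moduli scheme (\cite[V.2]{FC}), so $(B_\Gamma\times B_\Gamma^t)^4$ is constant.
By rigidity, its direct factor $B_\Gamma$ is constant, together with its polarization and level structure.
Thus $\Gamma\to\cM$ is constant.

Since $X\to\cM_R$ is finite, the closed fibre of $X$ has dimension zero.
Therefore $X$ is finite and birational over $R$, and $X=\Spec R$.
\end{proof}

\subsection{Dieudonn\'e modules}

\begin{df}
Let $\cC$ be the category of finitely generated $\Sg$-modules $M$ with linear maps
\[
F:\varphi^*M\to M,\qquad V:M\to\varphi^*M,\qquad FV=p,\quad VF=p.
\]
An object is called \emph{free} if its underlying module is free.
\end{df}

No connection is part of the data.
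Since $\varphi$ is flat, $\cC$ is abelian and $\varphi^*$ is an exact endofunctor of it.
The map $F:\varphi^*M\to M$ is a morphism in $\cC$, and it is bijective after inverting $p$.

For a $p$-divisible group $G$ over $R$, let $\D(G)\in\cC$ be the value on $\Sg$ of its contravariant Dieudonn\'e crystal \cite{BBM}.
Over $L$ we evaluate on $O$.
For an abelian scheme $C$ we put $\D(C)=\D(C[p^\infty])$.

\begin{thm}[de Jong {\cite[Main Theorem 1, Lemma 2.4.4]{dJ1}}]\label{dj}
The functor $\D$ is an anti-equivalence from $p$-divisible groups over $R$ to free objects of $\cC$ equipped with an integrable, topologically quasi-nilpotent connection for which $F$ and $V$ are horizontal.
The analogous statement holds for $L$ and $O$.
\end{thm}

\begin{thm}[Raynaud {\cite[Th\'eor\`eme 3.1.1]{BBM}}]\label{ray}
A finite locally free commutative group scheme over a local ring is a closed subgroup scheme of an abelian scheme.
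\end{thm}

\begin{thm}[Kedlaya, Shiho; {\cite[Theorem 5.1]{Ke}, \cite{Sh}}]\label{ks}
Let $S$ be smooth over $k$, and let $U\subset S$ be open with complement of codimension at least two.
Then restriction is an equivalence between convergent $F$-isocrystals on $S$ and on $U$.
\end{thm}

The following lemma lets us ignore connections. The method is standard (compare \cite{Fa,La}).

\begin{lem}\label{conn}
\begin{enumerate}[{\rm (1)}]
\item Let $E$ be a finite projective $\Sg[1/p]$-module with an isomorphism $F:\varphi^*E\to E$. There is at most one connection on $E$ for which $F$ is horizontal.
\item If $P\in\cC$ is free, then $\varphi^*P\simeq\D(G)$ for some $p$-divisible group $G$ over $R$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The difference $\delta$ of two such connections is an $\End(E)$-valued form satisfying $\delta=F\,\varphi^*(\delta)\,F^{-1}$.
We have $\varphi^*dx_i=px_i^{p-1}dx_i$.
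So if $\delta$ vanishes modulo $J^n$, then it vanishes modulo $J^{n+1}$.
Hence $\delta=0$.

(2) Let $a,b$ be the matrices of $F,V$ on $P$, and put $N=\varphi^*P$.
A connection on $N$ with matrix $\omega$ makes $F$ horizontal if and only if
\[
\omega=\varphi(a)\,\frac{\varphi^*\omega}{p}\,\varphi(b)-\frac{\varphi^*(da)}{p}\,\varphi(b).
\]
The right side is integral, and it is a $J$-adic contraction in $\omega$.
So there is a solution $\nabla$, and $V=pF^{-1}$ is horizontal for it as well.
The curvature satisfies the same equation as $\delta$ in (1), so it is zero.

The sequence $\varphi^*N/p\xrightarrow{F}N/p\xrightarrow{V}\varphi^*N/p$ is exact and horizontal.
On its outer terms $\nabla(\partial/\partial x_i)^p=0$, since they are Frobenius pull-backs.
Therefore $\nabla(\partial/\partial x_i)^{2p}=0$ on $N/p$, and $\nabla$ is topologically quasi-nilpotent.
Now apply Theorem \ref{dj}.
\end{proof}

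\begin{cor}\label{cover}
Let $T\in\cC$ be killed by $p^m$.
There are an abelian scheme $C$ over $R$ and a surjection $\D(C)\to\varphi^*T$ in $\cC$.
\end{cor}

\begin{proof}
By Lemma \ref{free}, $T$ is a quotient of a free object $P$.
Write $\varphi^*P=\D(G)$.
Then $\varphi^*T$ is a quotient of $\D(G)/p^m$, which is the Dieudonn\'e module of $G[p^m]$.
By Theorem \ref{ray}, choose a closed immersion of $G[p^m]$ into an abelian scheme $C$.
The induced map $\D(C)\to\D(G)/p^m$ is surjective modulo $J$ by Dieudonn\'e theory over $k$.
It is therefore surjective by Nakayama's lemma.
\end{proof}

\section{Main result}

\begin{thm}\label{main}
Let $S$ be a smooth connected variety over a perfect field $k$ of characteristic $p$, and let $A$ be an abelian variety over its function field.
The following are equivalent.
\begin{enumerate}[{\rm (a)}]
\item $V_\ell A$ is unramified on $S$.
\item Every point of $S$ has a connected \'etale neighbourhood $S'$, with function field $K'$, over which there are abelian schemes $B,C$ and an isogeny
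\[
A_{K'}\times C_{K'}\longrightarrow B_{K'}.
\]
\end{enumerate}
\end{thm}

\subsection{Making a lattice free}

\begin{prop}\label{stable}
Assume that $k$ is algebraically closed.
Let $D\in\cC$ be $p$-torsion free, with $D[1/p]$ projective over $\Sg[1/p]$.
Then there are an abelian scheme $C$ and a $p$-divisible group $G$ over $R$, and an isomorphism compatible with $F$
\[
\D(G)[1/p]\simeq D[1/p]\oplus\D(C)[1/p].
\]
\end{prop}

\begin{proof}
We use induction on $r=\pd D$, which is finite because $\Sg$ is regular.
If $D$ is free, take $C=0$ and use Lemma \ref{conn}\,(2), together with the isomorphism $F:\varphi^*D[1/p]\to D[1/p]$.

Let $r\geq1$.
Lemma \ref{key} gives a morphism $D\to T$ in $\cC$ such that $T$ is killed by a power of $p$, $\pd T\leq r$, and $\Ext^r(T,\Sg)\to\Ext^r(D,\Sg)$ is surjective.
By flatness, $\varphi^*D\to\varphi^*T$ has the same properties.
Choose a surjection $\D(C_1)\to\varphi^*T$ as in Corollary \ref{cover}, and define $D_1\in\cC$ by
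\[
0\to D_1\to\varphi^*D\oplus\D(C_1)\to\varphi^*T\to0 .
\]
Then $D_1$ is $p$-torsion free, and $D_1[1/p]\simeq D[1/p]\oplus\D(C_1)[1/p]$.
For $i\geq1$ we have an exact sequence
\[
\Ext^i(\varphi^*T,\Sg)\to\Ext^i(\varphi^*D,\Sg)\to\Ext^i(D_1,\Sg)\to\Ext^{i+1}(\varphi^*T,\Sg).
\]
It shows that $\Ext^i(D_1,\Sg)=0$ for $i\geq r$.
Hence $\pd D_1\leq r-1$, and the induction hypothesis applies to $D_1$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
If (b) holds, then $V_\ell A$ is \'etale locally a summand of an unramified representation, so (a) holds.
Conversely, assume (a).

\subsubsection{Reduction}
It suffices to treat a closed point $s$.
The data in (b) descend from $\bar k$ to a finite extension of $k$, so we may assume that $k$ is algebraically closed.
Choose \'etale coordinates $x_1,\dots,x_d$ centred at $s$.
They identify $\widehat{\cO}_{S,s}$ with $R$.

The variety $A$ has good reduction at every point of codimension one (\cite[7.4/5]{BLR}).
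Spreading out and gluing by (E1), we extend it to an abelian scheme over an open set $U$ whose complement has codimension at least two.

\subsubsection{The lattice attached to $A$}
By Theorem \ref{ks}, the Dieudonn\'e $F$-isocrystal of $A$ on $U$ extends to $S$.
Evaluate it on a formal lift of an affine neighbourhood of $s$, with the Frobenius lift $x_i\mapsto x_i^p$, and extend scalars to $\Sg$.
We obtain a finite projective $\Sg[1/p]$-module $E$ with a connection and a horizontal isomorphism $F:\varphi^*E\to E$.
Since $\Spec L$ maps to $U$, there is an isomorphism
\begin{equation}\label{generic}
E\otimes_{\Sg}O\simeq\D(A_L)[1/p]
\end{equation}
compatible with $F$ and the connections.
Inside this space put
\[
D=E\cap\D(A_L).
\]
Clearly $D[1/p]=E$.
Write $E$ as a direct summand of $\Sg[1/p]^n$.
Then $\D(A_L)\subset p^{-a}O^n$ for some $a$.
Since $\Sg[1/p]\cap O=\Sg$, we get $D\subset p^{-a}\Sg^n$, so $D$ is finitely generated.

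The $x_i$ form a $p$-basis of both $R$ and $L$.
So for an $O$-module, the functors $\varphi^*$ formed over $\Sg$ and over $O$ agree.
By flatness, $\varphi^*D=\varphi^*E\cap\varphi^*\D(A_L)$.
Hence $F$ and $V=pF^{-1}$ make $D$ an object of $\cC$.

\subsubsection{The abelian schemes over $R$}
Apply Proposition \ref{stable} to $D$.
We obtain $C$ and $G$ over $R$, and an isomorphism $\D(G)[1/p]\simeq E\oplus\D(C)[1/p]$ compatible with $F$.
It is horizontal by Lemma \ref{conn}\,(1).
By \eqref{generic} and Theorem \ref{dj} over $L$, there is an isogeny
\[
(A_L\times C_L)[p^\infty]\longrightarrow G_L .
\]
Let $H$ be its kernel, and put $B_L=(A_L\times C_L)/H$.
Then $B_L[p^\infty]\simeq G_L$.
The Galois action on $V_\ell B_L$ is trivial, by (a) and because $R$ is strictly henselian.
By Proposition \ref{extend}, $B_L$ extends to an abelian scheme $B$ over $R$.

\subsubsection{Approximation}
Let $R^h$ be the henselization of $\cO_{S,s}$.
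Choose $f\neq0$ in $\cO_{S,s}$ such that $\Spec\cO_{S,s}[1/f]$ maps to $U$.
For an $R^h$-algebra $R'$, let $\Phi(R')$ be the set of isomorphism classes of triples consisting of two abelian schemes $B',C'$ over $R'$ and an isogeny $A\times C'\to B'$ over $R'[1/f]$.
The functor $\Phi$ commutes with filtered colimits.

By (E1), the isogeny $A_L\times C_L\to B_L$ extends over $R[1/f]$, and so does an inverse of it up to an integer.
Thus $\Phi(R)\neq\emptyset$.
Artin's approximation theorem \cite[Theorem 1.12]{Ar} gives $\Phi(R^h)\neq\emptyset$.
An element of this set is defined over an \'etale neighbourhood of $s$, and (b) follows. \qed

\section{The auxiliary factor is necessary}
In this section $k$ is algebraically closed, $R=k[[x,y]]$, and $L$ is its fraction field.

\begin{thm}\label{example}
There are an \'etale neighbourhood $(S,s)$ of the origin in $\mathbb A^2_k$ and a principally polarized abelian scheme $A$ of relative dimension two over $S\setminus\{s\}$ such that $A_L$ is not isogenous to the generic fibre of an abelian scheme over $R=\widehat{\cO}_{S,s}$.
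\end{thm}

Let $\cM$ be the moduli scheme over $k$ of principally polarized abelian surfaces with a full level structure, of level at least three and prime to $p$.
It is smooth and quasi-projective.
For every $p$ there is a non-constant morphism
\[
\gamma:\PP^1\longrightarrow\cM
\]
whose image consists of supersingular points (Moret-Bailly \cite{MB}, Katsura--Oort \cite{KO}).
Only finitely many points of $\cM$ are superspecial.
So we can fix $e\in\PP^1(k)$ such that $z=\gamma(e)$ has $a$-number one.

\subsection{An arc with irreducible monodromy}

\begin{lem}\label{arc}
There is a morphism $\alpha:\Spec k[t]^h_{(t)}\to\cM$, centred at $z$, with the following property.
The corresponding abelian surface over $k((t))$ is ordinary, and Galois acts irreducibly on its geometric $p$-torsion points.
\end{lem}

\begin{proof}
We recall why the Hasse invariant has non-zero differential at $z$.
Let $H$ be the first de Rham cohomology at $z$.
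Let $H_1,H_2\subset H$ be the Lagrangian subspaces given by the Hodge filtration and the conjugate filtration.
The Hasse invariant is the determinant of $H_2\to H/H_1$.
The intersection $H_1\cap H_2$ is a line, say $kw$.
In a first order deformation $H_2$ is horizontal, while $H_1$ moves by an arbitrary symmetric form $q$ on $H_1$.
The derivative of the determinant is a non-zero multiple of $q(w,w)$.

We can therefore choose a smooth curve through $z$ along which the Hasse invariant vanishes to order one at $z$.
This gives $\alpha$.
Let $A'$ be the resulting abelian scheme over $k[[t]]$.
Its generic fibre is ordinary.

Frobenius acts semilinearly on the rank two module $H^1(A',\cO)$.
Its determinant has valuation one, and it is nilpotent modulo $t$ because $z$ is supersingular.
Suppose that a saturated submodule of rank one were stable.
Then Frobenius would be divisible by $t$ on it and on the quotient, so the determinant would have valuation at least two.
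Hence $H^1(A',\cO)[1/t]$ has no stable line.

Over a separable closure of $k((t))$, the fixed vectors of Frobenius form an $\Fp$-structure on this space.
It is dual to the group of geometric $p$-torsion points.
A Galois stable line in it would descend to a Frobenius stable line, so there is none.
\end{proof}

\subsection{Deformation of the pencil}
Let $X$ be the blow-up of $\Spec R$ at the closed point.
Let $Z=\PP^1$ be the exceptional curve and $\rho:X\to\PP^1$ the projection.
Let $Y\simeq\Spec k[[x]]$ be the strict transform of $y=0$.
We choose the coordinate on $\PP^1$ so that $Y\cap Z=\{e\}$.

Fix a power $N$ of $p$ such that
\begin{equation}\label{van}
H^1(\PP^1,\gamma^*T_{\cM}\otimes\cO(n))=0\qquad\text{for all } n\geq N-1 .
\end{equation}
Define $\beta:Y\to\cM$ by substituting $t=x^N$ in $\alpha$.

\begin{lem}\label{deform}
There is a morphism $g:X\to\cM$ with $g|_Z=\gamma$ and $g|_Y=\beta$.
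It can be chosen to come from the blow-up of an \'etale neighbourhood $(S,s)$ of the origin of $\mathbb A^2$.
\end{lem}

\begin{proof}
Let $X_n$ be the $n$-th infinitesimal neighbourhood of $Z$, and put $Y_n=Y\cap X_n=\Spec k[x]/(x^{n+1})$.
We construct compatible maps $g_n:X_n\to\cM$ which agree with $\beta$ on $Y_n$.
Both $\beta$ and $\gamma\rho$ are constant with value $z$ on $Y_{N-1}$.
So we can start with $g_{N-1}=\gamma\rho$.

Suppose that $g_n$ is given, with $n\geq N-1$.
It glues with $\beta$ to a map on the scheme-theoretic union $X_n\cup Y_{n+1}$.
The ideal of this union in $X_{n+1}$ has square zero and is isomorphic to $\cO_Z(n+1)(-e)\simeq\cO_Z(n)$.
As $\cM$ is smooth, the obstruction to extending the map to $X_{n+1}$ lies in the group \eqref{van}.
This gives $g_{n+1}$.
Since $X$ is proper over $R$, the system $(g_n)$ comes from a morphism $g$ by \cite[III, 5.4.1]{EGA}.

The schemes $X,Y,Z$ and the maps $\gamma,\beta$ are defined over the henselization $R^h$ of $k[x,y]_{(x,y)}$.
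Morphisms $g$ with the two prescribed restrictions form a functor on $R^h$-algebras which commutes with filtered colimits.
We have found a point of it over $R$.
By \cite[Theorem 1.12]{Ar} it has a point over $R^h$, and this point spreads out to an \'etale neighbourhood.
\end{proof}

\subsection{Proof of Theorem \ref{example}}
Let $A$ be the pull-back of the universal abelian surface along the map of Lemma \ref{deform}.
It is an abelian scheme on the blow-up of $S$, and in particular on $S\setminus\{s\}$ and on $X$.

The ordinary locus $X^\circ\subset X$ is open, normal and connected, and it contains the generic point of $Y$.
The maximal \'etale quotient of $A[p]$ is a local system on $X^\circ$.
Its restriction to the generic point of $Y$ is irreducible by Lemma \ref{arc}, since $k((x))/k((x^N))$ is purely inseparable.
The Galois group of $L$ surjects onto $\pi_1(X^\circ)$.
Hence $A[p](\bar L)$ is irreducible.

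For an abelian variety $A'$ isogenous to $A_L$, put $T(A')=\varprojlim A'[p^n](\bar L)$.
By irreducibility, all Galois stable lattices in $T(A')\otimes\Q$ are homothetic.
This has two consequences.
\begin{enumerate}[(i)]
\item Every finite Galois stable subgroup of $A'[p^\infty](\bar L)$ equals $A'[p^b](\bar L)$ for some $b\geq0$.
\item Every finite connected subgroup scheme of $A'$ is the kernel of an iterated Frobenius $A'\to A'^{(p^a)}$.
\end{enumerate}
For (ii), note that $A'[p^\infty]^0$ is of multiplicative type with character module $T(A'^t)$.
Its finite subgroup schemes correspond to the finite quotients of this Galois module.
Since $A'^t$ is also isogenous to $A_L$, they are the groups $A'[p^a]^0$.
These are the Frobenius kernels because $A'$ is ordinary.

Now suppose that $B$ is an abelian scheme over $R$ and that $f:B_L\to A_L$ is an isogeny, with kernel $H$.
The prime-to-$p$ part of $H$ extends to a finite \'etale subgroup scheme of $B$.
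After dividing by it, we may assume that $H$ has $p$-power order.
By (ii), after replacing $B$ by some $B^{(p^a)}$, we may also assume that $H$ is \'etale.

By (i), $H(\bar L)=B[p^b](\bar L)$ for some $b$.
So $[p^b]=f'f$ for an isogeny $f':A_L\to B_L$ with connected kernel.
Using (ii) again, we obtain $B_L\simeq A_L^{(p^c)}$ for some $c$.
By (E1), this extends to an isomorphism
\[
B_X\simeq A_X^{(p^c)}.
\]
Hence $A_Z^{(p^c)}$ is constant.
By rigidity, so are its polarization and its level structure.
But its classifying map is the composite of $\gamma$ with the $c$-fold Frobenius of the moduli scheme, which is a finite morphism.
This contradicts the choice of $\gamma$. \qed

\begin{cor}\label{poincare}
There are a smooth connected surface $S$, a closed point $s$, an abelian scheme $B$ over $S$ and an idempotent $\varepsilon\in\End(B)\otimes\Q$ with the following property.
The idempotent $\varepsilon$ has no image in the category of abelian schemes up to isogeny, either over $S$ or over $\widehat{\cO}_{S,s}$.
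\end{cor}

\begin{proof}
Take $A$ as in Theorem \ref{example}.
By Zariski--Nagata purity and Theorem \ref{main}, we may replace $S$ by an \'etale neighbourhood of $s$ over which $A_K\times C_K$ is isogenous to $B_K$.
The projector onto $A_K$ lies in $\End(B)\otimes\Q$ by (E1).
An image of it over $R$ would be an abelian scheme with generic fibre isogenous to $A_L$.
\end{proof}

\section{Smooth $1$-motives}
In this section $k$ is perfect and $S$ is smooth and connected.
We write $\DM(S)$ for the category of \'etale motives with rational coefficients.
We use its standard properties: localization, purity, continuity and invariance under purely inseparable field extensions \cite{Ay,CD}.

A Deligne $1$-motive $[X\to G]$ over $S$, with $X$ a lattice and $G$ an extension of an abelian scheme by a torus, defines an object of $\DM(S)$.
We place $X$ in degree zero.
This object is dualizable and its formation commutes with base change \cite{AHP,PL1}.
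Its covariant $\ell$-adic realization is the rational Tate module \cite{PL2}.
Over a perfect field, the construction is fully faithful on the abelian category of $1$-motives up to isogeny \cite{Or}.

\begin{df}\label{smooth}
A \emph{smooth $1$-motive} over $S$ is a dualizable object of $\DM(S)$ whose pull-back to the perfect closure of each residue field of $S$ is the motive of a Deligne $1$-motive.
\end{df}

By the facts just recalled, every direct summand of the motive of a Deligne $1$-motive is a smooth $1$-motive.

\begin{thm}\label{motives}
\begin{enumerate}[{\rm (1)}]
\item Every smooth $1$-motive over $S$ is, \'etale locally, a direct summand of the motive of a Deligne $1$-motive.
\item If $k$ is algebraically closed, there is a smooth $1$-motive over a smooth surface which is not \'etale locally the motive of a Deligne $1$-motive.
\end{enumerate}
\end{thm}

\begin{lem}\label{ff}
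Let $M$ and $M'$ be smooth $1$-motives over $S$.
\begin{enumerate}[{\rm (1)}]
\item $\Hom_S(M'(c),M[n])=0$ for $c\geq1$ and $n\leq-1$.
\item The map $\Hom_S(M',M)\to\Hom_K(M'_K,M_K)$ is bijective.
\end{enumerate}
\end{lem}

\begin{proof}
We first check (1) over a perfect field.
By cancellation we can compute in effective motives.
Write $M=[X\to G]$ and $M'=[X'\to G']$, and let $X_*$ be the rational cocharacter lattice of the torus of $G$.
Voevodsky's contraction vanishes on lattices and on abelian varieties, and sends the torus to $X_*$.
So the effective internal Hom from $\Q(1)$ to $M$ is $X_*$, and the group in (1) equals $\Hom(M'(c-1),X_*[n])$.
For $c\geq2$ this is zero, because the contraction of $X_*$ is zero.
For $c=1$ it is zero, because $\Hom(G',X_*)=0$ and sheaves have no negative Ext groups.

Let $Z\subset S$ be smooth, connected and closed, of codimension $e\geq1$.
Since $M$ is dualizable, localization and purity give an exact sequence
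\begin{multline*}
\Hom_Z(M'(c+e),M[n-2e])\to\Hom_S(M'(c),M[n])\\
\to\Hom_{S\setminus Z}(M'(c),M[n])\to\Hom_Z(M'(c+e),M[n-2e+1]).
\end{multline*}
Any dense open subset of $S$ is reached by removing finitely many such strata in turn.

We prove (1) by induction on $\dim S$.
A class vanishes at the generic point, hence on a dense open subset by continuity.
Restriction to this subset is injective by the exact sequence and the induction hypothesis.

For (2), take $c=n=0$.
Both outer terms vanish by (1), and we conclude by continuity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{motives}]
(1) Let $M$ be a smooth $1$-motive.
Its generic fibre comes from a Deligne $1$-motive over a finite purely inseparable extension of $K$.
A suitable Frobenius twist of this $1$-motive is isogenous to it and is defined over $K$.
So $M_K$ is the motive of some $[X\to G]$ over $K$.
Let $T$ and $A$ be the torus and the abelian quotient of $G$.

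The $\ell$-adic realization of $M$ is dualizable, hence lisse.
So the rational Tate module of $[X\to G]$ is unramified on $S$, and so are its weight graded pieces.
Working \'etale locally, we may assume that $X$ and $T$ are split.
By Theorem \ref{main}, we may also assume that there is an isogeny $q:A\times C_K\to B_K$, with $B$ and $C$ abelian schemes over $S$.

Choose $q':B_K\to A\times C_K$ with $q'q=[n]$ and $n\geq1$.
Let $G'$ be the pull-back of the extension $G\times C_K$ along $q'$.
The maps $[n]$ and $q$ define an isogeny $G\times C_K\to G'$.
Let $u:X\to G'$ be the resulting map.
Then $M_K$ is a direct summand of the motive of $[X\xrightarrow{u}G']$, and the Tate module of the latter is unramified on $S$.

We claim that $[X\to G']$ extends locally to $S$.
Since $S$ is regular, rational sections of $B$ and $B^t$ extend to $S$ (\cite[8.4/6]{BLR}).
By the Weil--Barsotti formula, $G'$ therefore extends to an extension $\mathcal G$ of $B$ by $T$.
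For $x$ in a basis of $X$, the image of $u(x)$ in $B(K)=B(S)$ lifts Zariski locally to $\mathcal G$.
So we may write $u(x)=g_xt_x$ with $g_x\in\mathcal G(S)$ and $t_x\in T(K)$.

Consider a point of codimension one, with valuation $v$.
Over its strict henselization, $g_x$ has a compatible system of $\ell$-power roots.
By Kummer theory, inertia acts trivially on the Tate module only if $v(t_x)=0$ for all $x$.
Hence $t_x\in T(S)$, which proves the claim.
By Lemma \ref{ff}\,(2), $M$ is a direct summand of the motive of $[X\to\mathcal G]$.

(2) Take $S,s,B,\varepsilon$ as in the proof of Corollary \ref{poincare}.
Let $M$ be the image of $\varepsilon$ on the motive of $[0\to B]$.
It is a smooth $1$-motive, and $M_K$ is the motive of $[0\to A_K]$.

Suppose that $M$ came from a Deligne $1$-motive over a connected \'etale neighbourhood of $s$.
By full faithfulness over the perfect closure of the function field, that $1$-motive would be an abelian scheme whose generic fibre becomes isogenous to $A$ there.
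Homomorphisms of abelian varieties are unchanged by purely inseparable field extensions.
This contradicts Theorem \ref{example}.
\end{proof}

\appendix
\section{Two lemmas on modules with $F$ and $V$}
This appendix uses nothing from the body of the paper except the definition of $\cC$.
The first lemma is a variant of the resolutions used by Kisin \cite[\S2.3]{Ki} and Lau \cite{La} to classify finite flat group schemes.
We make no assumption on the projective dimension.

\begin{lem}\label{free}
Every object $M$ of $\cC$ is a quotient of a free object.
\end{lem}

\begin{proof}
Choose surjections $a:P_0\to\varphi^*M$ and $b:P_1\to M$ from finite free modules.
Put $P=P_0\oplus P_1$, and define
\[
u=(Fa,b):P\to M,\qquad u'=(a,Vb):P\to\varphi^*M .
\]
Let $f=\mathrm{diag}(1,p)$ and $v=\mathrm{diag}(p,1)$, acting on $P$.
Then $uf=Fu'$ and $u'v=Vu$.

The maps $\varphi^*u$ and $u'$ are surjections onto $\varphi^*M$ from free modules of the same rank.
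Over a local ring, each of them is the sum of a minimal free cover and a zero map.
So there is an isomorphism $\theta:\varphi^*P\to P$ with $u'\theta=\varphi^*u$.
The maps $f\theta$ and $\theta^{-1}v$ make $P$ an object of $\cC$, and $u$ is a morphism.
\end{proof}

\begin{lem}\label{key}
Let $D\in\cC$ be $p$-torsion free, with $D[1/p]$ projective over $\Sg[1/p]$ and $r=\pd D\geq1$.
Then there is a morphism $D\to T$ in $\cC$ such that
\begin{enumerate}[{\rm (a)}]
\item $T$ is killed by a power of $p$, and $\pd T\leq r$;
\item $\Ext^r(T,\Sg)\to\Ext^r(D,\Sg)$ is surjective.
\end{enumerate}
\end{lem}

\begin{proof}
The module $\Ext^r(D,\Sg)$ is finitely generated and vanishes after inverting $p$.
Choose $m\geq1$ such that $p^m$ kills it, and put $\bar D=D/p^m$.
The sequence $0\to D\xrightarrow{p^m}D\to\bar D\to0$ shows that
\begin{equation}\label{onto}
\Ext^r(\bar D,\Sg)\to\Ext^r(D,\Sg)\quad\text{is surjective.}
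\end{equation}
But $\pd\bar D=r+1$, so we have to modify $\bar D$.

Put $\Lambda=\Sg/p^m$, a Cohen--Macaulay local ring.
Let $\cC_m\subset\cC$ be the abelian subcategory of objects killed by $p^m$.
By Lemma \ref{free}, each of its objects is a quotient of a $\Lambda$-free one.
If $Q\in\cC_m$ is $\Lambda$-free, then so is $Q^\vee=\Hom_\Lambda(Q,\Lambda)$, with structure maps $F=V_Q^\vee$ and $V=F_Q^\vee$.

Again by Lemma \ref{free}, $D$ has a resolution of length $r$ by free objects of $\cC$.
Since $D$ is $p$-torsion free, its reduction modulo $p^m$ is a $\Lambda$-free resolution $P_\bullet$ of $\bar D$ in $\cC_m$.
Let $P^\bullet$ be the dual complex, placed in degrees $0,\dots,r$.
Choose a quasi-isomorphism in $\cC_m$
\[
\widetilde Q^\bullet\longrightarrow\tau_{\leq r-1}P^\bullet ,
\]
where the $\widetilde Q^i$ are $\Lambda$-free and vanish for $i\geq r$.
Such a map exists by the usual descending construction with fibre products, which only needs every object to be a quotient of a $\Lambda$-free one.
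Let $Q^\bullet$ be the subcomplex formed by the terms of degree $\geq0$.
The resulting map $Q^\bullet\to P^\bullet$ is surjective on $H^0$ and bijective on $H^j$ for $1\leq j\leq r-1$.

Let $Q_\bullet$ be the dual of $Q^\bullet$, and put $T=H_0(Q_\bullet)$.
The dual map $P_\bullet\to Q_\bullet$ induces a morphism $\bar D\to T$ in $\cC_m$.

We claim that $Q_\bullet$ is a resolution of $T$.
For $1\leq j\leq r-1$ we have $H^j(Q^\bullet)=\Ext^j_\Lambda(\bar D,\Lambda)$.
Since $\bar D$ has finite projective dimension over $\Lambda$, the Auslander--Buchsbaum formula shows that this module vanishes at all primes of $\Lambda$ of height less than $j$.
As $\Lambda$ is Cohen--Macaulay, it follows that
\[
\Ext^i_\Lambda(H^j(Q^\bullet),\Lambda)=0\qquad\text{for } i<j .
\]
The spectral sequence $\Ext^i_\Lambda(H^j(Q^\bullet),\Lambda)\Rightarrow H_{j-i}(Q_\bullet)$ now gives $H_n(Q_\bullet)=0$ for $n>0$.
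This proves the claim.

Thus $\pd_\Lambda T\leq r-1$, and so $\pd T\leq r$. This is (a).

For $\Lambda$-modules there is a natural isomorphism $\Ext^r(-,\Sg)\simeq\Ext^{r-1}_\Lambda(-,\Lambda)$.
It identifies the map $\Ext^r(T,\Sg)\to\Ext^r(\bar D,\Sg)$ with the surjection $H^{r-1}(Q^\bullet)\to H^{r-1}(P^\bullet)$.
Together with \eqref{onto}, this gives (b).
\end{proof}

\end{document}
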